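\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Example}{Example}
\newtheorem{Definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\begin{center}
{\Large\bf Difference families with large block size}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
The cyclotomic existence theorems for difference families with block size $k$ need a finite field whose order is exponential in $k$. We show that a quasi-polynomial order suffices and that no field is needed. A cyclic $(v,k,1)$ difference family exists for every admissible $v\ge k^{C\log k}$, where $C$ is an absolute constant. In a field of non-prime order, $v\ge k^C$ is enough. Quasi-polynomial bounds also hold for relative difference families in all abelian groups with few involutions. As applications, cyclic Steiner $2$-designs and the exact size of a largest $(v,k,1)$ optical orthogonal code are obtained for all $v\ge k^{C\log k}$. The proof begins by showing that $\Z_v$ has a difference basis of size $(1+o(1))\sqrt v$, which solves a problem stated by Banakh and Gavrylkiv.

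\section{Introduction}

All groups are finite, abelian and written additively. Square brackets denote multisets, also called lists, and unions of lists keep multiplicities. We put $I_n=\{1,\dots,n\}$. For a group $G$, let $\iota(G)=|G/2G|$; this is also the number of solutions of $2g=0$. For a list $B=[b_1,\dots,b_k]$ on $G$, let $\Delta B=[b_i-b_j:i\ne j]$. For a family $\mathfrak B$ of lists, $\Delta\mathfrak B$ is the union of the $\Delta B$ with $B\in\mathfrak B$. The letters $c$ and $C$ denote positive absolute constants, which may change from one statement to another. All constants implied by $O(\cdot)$ are absolute.

\begin{Definition}\label{def:DF}
Let $k\ge3$, let $G$ be a group, and let $X=-X$ be a subset of $G$ containing all solutions of $2g=0$. A $(G,X,k,1)$ {\em difference family} {\rm(DF)} is a family $\mathfrak B$ of $k$-subsets of $G$ with $\Delta\mathfrak B=G\setminus X$. The triple $(G,X,k)$ is {\em admissible} if
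\begin{itemize}
\item[$1)$] $k(k-1)$ divides $|G\setminus X|$;
\item[$2)$] when $k$ is odd, a system of representatives for the pairs $\{g,-g\}$ in $G\setminus X$ has its sum in $2G$.
\end{itemize}
\end{Definition}

Admissibility is necessary, since a block has $k(k-1)$ differences and
\begin{equation}\label{eq:parity}
\sum_{i<j}(b_i-b_j)\equiv(k-1)\sum_i b_i\pmod{2G}.
\end{equation}
The requirement on $X$ is also forced, because an involution occurs an even number of times in $\Delta\mathfrak B$. When $X$ is a subgroup of order $g$ and $|G|=v$, we have a relative $(v,g,k,1)$-DF. When $X=\{0\}$, we have an ordinary $(v,k,1)$-DF.

\begin{Example}
The blocks $\{0,1,4\}$ and $\{0,2,9\}$ form a $(\Z_{15},\{0,5,10\},3,1)$-DF. The triple $(\Z_{14},\{0,7\},3)$ satisfies condition $1)$ but not condition $2)$.
\end{Example}

The existence of cyclic $(v,k,1)$-DFs was settled for $k=3$ by Peltesohn \cite{Pe} and for $k=4$ by Zhang, Feng and Wang \cite{ZFW}. For arbitrary $k$, the basic method is cyclotomy. Wilson \cite{Wi} constructed a $(q,k,1)$-DF in $\F_q$ for every admissible prime power $q>\binom k2^{k(k-1)}$, and Buratti and Pasotti \cite{BP} lowered the bound to $\binom k2^{2k}$. Recent computer searches for smaller examples are reported in \cite{FR}.

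The strong difference families of Buratti \cite{B99} extend the method to $(H\times\F_q,H\times\{0\},k,1)$-DFs. Chang, Costa, Feng and Wang \cite{CCFW}, whose paper is our starting point, use strong difference families of special types to reduce the required size of $q$. Their bounds remain exponential in $k$ whenever more than one cyclotomic class is involved. For the Paley families, where $|H|=k$, the bound is $k^{(2+o(1))k}$. For general $v$ and fixed $k$, Chee \cite{Ch} recently obtained packings that cover all but $o(v)$ differences of $\Z_v$.

This paper removes both the exponential bound and the dependence on a field.

\begin{Theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k\ge3$, let $G$ be a group of order $v$, and put $\iota=\iota(G)$. Suppose that one of the following holds:
\begin{itemize}
\item[{\rm(a)}] $G$ has a subgroup $H$ of order $h$ such that $G/H$ is cyclic, or elementary abelian of odd order, and $v\ge(kh)^{C\log(kh)}$;
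\item[{\rm(b)}] $G$ is elementary abelian of odd non-prime order and $v\ge k^C$;
\item[{\rm(c)}] $v\ge\exp(C\log^6(k\iota))$.
\end{itemize}
Let $X$ be as in Definition $\ref{def:DF}$, with $|X|\le v/(k\iota\log v)^C$. Then a $(G,X,k,1)$-DF exists if and only if $(G,X,k)$ is admissible.
\end{Theorem}

Case (a) with $h=1$ covers every cyclic group. It allows block sizes up to $\exp(c\sqrt{\log v})$, whereas the bound of \cite{BP} allows $k=O(\log v/\log\log v)$ and requires a prime power. Case (a) also covers the groups $H\times\F_q$, with no strong difference family assumed. Case (b) is best possible apart from the value of $C$, since a nonempty DF needs $v>k(k-1)$.

The first step of the proof concerns {\em difference bases}, that is, subsets $P$ of $G$ with $P-P=G$. Such a set has at least $\sqrt{|G|}$ elements. Banakh and Gavrylkiv \cite{BG} give difference bases of $\Z_v$ of size $(1.1526\ldots+o(1))\sqrt v$, and record as an open problem whether the constant can be $1$.

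\begin{Theorem}\label{thm:basis}
The group $\Z_v$ has a difference basis of size $\bigl(1+O(e^{-c\sqrt{\log v}})\bigr)\sqrt v$.
\end{Theorem}

Theorem \ref{thm:basis} is proved in Section 2. In Section 3 it yields families of very large blocks that cover almost every difference once. Section 4 shows that a complete $k$-partite graph of polynomial size still decomposes into $k$-cliques after a sparse regular subgraph is deleted. In Section 5 we cut the large blocks into such $k$-partite graphs, and cover the missing differences by borrowing a regular subgraph from each. Applications are given in Section 6, and Section 7 contains some remarks.

The plan of repairing an algebraic structure by local trades follows Keevash \cite{Ke}. Our absorbers are analogues for differences of those of Barber, K\"uhn, Lo and Osthus \cite{BKLO} and of the omni-absorbers of Delcourt and Postle \cite{DP}. Absorption in groups was developed by M\R{}\"uyesser and Pokrovskiy \cite{MP}. We use no theorem from these papers.

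We do use Singer difference sets \cite{Si} and the three results below. Write $\Omega(k,n)$ for the complete $k$-partite graph with parts of size $n$. A {\em transversal design} TD$(k,n)$ is a decomposition of its edges into $k$-cliques.

\begin{Theorem}\label{thm:known}
\begin{itemize}
\item[$1)$] {\rm\cite{CES}} A {\rm TD}$(k,m)$ exists whenever $k\ge3$ and $m\ge k^C$.
\item[$2)$] {\rm\cite{Li}} For every $a\ge2$ there is a prime $p\equiv1\pmod a$ with $p\le a^C$.
\item[$3)$] {\rm\cite{In}} Consecutive primes $p<p'$ satisfy $p'-p=O(p^{2/3})$.
\end{itemize}
\end{Theorem}

\begin{Theorem}[Local lemma \cite{EL,LS,HS}]\label{thm:LLL}
In each of the following situations, with positive probability no member of a finite family of bad events occurs.
\begin{itemize}
\item[$1)$] Each bad event involves at most $s$ of a set of independent random variables. For each variable, the probabilities of the bad events involving it sum to at most $1/(8s)$.
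\item[$2)$] The $\sigma_i$ are independent uniform permutations of disjoint sets, and each bad event is a conjunction of at most $s$ conditions $\sigma_i(x)=y$. For each argument $x$, and for each value $y$, the probabilities of the bad events involving it sum to at most $1/(8s)$.
\end{itemize}
\end{Theorem}

\begin{Theorem}[Freedman \cite{Fr}]\label{thm:Fr}
Let $\xi_1,\dots,\xi_l\in[0,s]$ be revealed successively in a random process. If their conditional expectations, given the past, always sum to at most $m$, then for $\tau>0$,
$$\Pr\Bigl(\sum_i\xi_i\ge m+\tau\Bigr)\le\exp\Bigl(-\frac{\tau^2}{2s(m+\tau)}\Bigr).$$
\end{Theorem}

\section{Difference bases of cyclic groups}

In this section we use Singer sets as digit sets. R\'edei and R\'enyi \cite{RR} combined one Singer set with a difference basis of an interval. We replace the latter by a string of further Singer digits. Its differences do not form an interval, but they mostly lie in long intervals, and this lets us perturb the modulus. Carries in difference sets of digit sets are analysed for another purpose in \cite{LL}.

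\begin{Lemma}\label{lem:digit}
Let $r$ be a prime and $m=r^2+r+1$. There is a set $S$ of $r+1$ integers in $[0,m)$ such that the set $T=S-S$ is a complete residue system modulo $m$ and $|T\cap(T-1)|\ge m/5$.
\end{Lemma}

\begin{proof}
Let $S$ consist of the least nonnegative residues of a uniformly random translate of a Singer $(m,r+1,1)$ difference set. Then $T$ is a complete residue system. For $0<b<m$ there is a unique pair $s,s'\in S$ with $s-s'\equiv b\pmod m$. Here $s'$ is uniform in $[0,m)$, and $b\in T$ exactly when $s'+b<m$. Thus $\Pr(b\notin T)=b/m$ for $0\le b<m$. The expected size of $T\cap(T-1)$ is therefore at least
$$\sum_{b=0}^{(m-1)/2}\Bigl(1-\frac{2b+1}m\Bigr)=\frac{m^2-1}{4m}\ge\frac m5.$$
\end{proof}

Given such an $S$, define the {\em carry} $\kappa:\Z\to\Z$ by $z-m\kappa(z)\in T$, and let $\kappa^d$ be its $d$th iterate. Call $z$ a {\em jump} of $\kappa^d$ if $\kappa^d(z+1)\ne\kappa^d(z)$. Since $\kappa^d(z+m^d)=\kappa^d(z)+1$, the jumps form residue classes modulo $m^d$.

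\begin{Lemma}\label{lem:jump}
The jumps of $\kappa^d$ form at most $(4m/5)^d$ residue classes modulo $m^d$.
\end{Lemma}

\begin{proof}
The case $d=1$ follows from Lemma \ref{lem:digit}. As $T\subset(-m,m)$, we have $\kappa(z)\in\{\lfloor z/m\rfloor,\lceil z/m\rceil\}$, and so $|\kappa(z+1)-\kappa(z)|\le1$.

Every jump of $\kappa^d$ is a jump of $\kappa$. Fix a class of jumps of $\kappa$ modulo $m$, and let $z$ run through it modulo $m^d$. Then $\min\{\kappa(z),\kappa(z+1)\}$ runs once through the residues modulo $m^{d-1}$. Moreover, $z$ is a jump of $\kappa^d$ exactly when this minimum is a jump of $\kappa^{d-1}$. The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:basis}$]
We may assume that $v$ is large. Put $d=\lfloor\frac1{10}\sqrt{\log v}\rfloor$, choose a prime $r$ between $2^d$ and $2^{d+1}$, and take $m,S,\kappa$ as above. Then $m^d\le v^{1/50}$.

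Let $r_0$ be the largest prime with $m_0=r_0^2+r_0+1\le v/m^d$, and let $S_0,\kappa_0$ be the corresponding set and carry. Write $v=m_0m^d+f$. By Theorem \ref{thm:known}(3), $f=O(m^dm_0^{5/6})$, and so $0\le f\le m_0$. Put
$$P_0=S_0+m_0(S+mS+\dots+m^{d-1}S)\subset[0,m_0m^d).$$
Since $(r+1)^2\le m(1+1/r)$, we have
$$|P_0|^2\le v(1+1/r_0)(1+1/r)^d=v\bigl(1+O(d2^{-d})\bigr).$$

Let $\phi=\kappa^d\circ\kappa_0$. Every integer $z$ satisfies $z-m_0m^d\phi(z)\in P_0-P_0$. In particular, $\phi(z)\in\{0,1\}$ for $0\le z<m_0m^d$.

Take $f\le z<m_0m^d$ and put $a=\lfloor z/m_0\rfloor$. If $\phi(z)=0$, then $z\in P_0-P_0$. If $\phi(z-f)=1$, then $z-v\in P_0-P_0$. So if $P_0-P_0$ misses $z$ modulo $v$, then $\phi(z)\ne\phi(z-f)$. Both $\kappa_0(z)$ and $\kappa_0(z-f)$ lie in $\{a-1,a,a+1\}$, so in that case $a-1$ or $a$ is a jump of $\kappa^d$. The other values of $z$ in $[0,v)$ have $\lfloor z/m_0\rfloor\in\{0,m^d\}$. By Lemma \ref{lem:jump}, all missed residues lie in $m_0A+[0,m_0)$ for a nonempty set $A$ with $|A|\le2(4m/5)^d+2$.

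Put $u=\lceil\sqrt{|A|m_0}\,\rceil$. The differences between $m_0A+\{u,2u,\dots,\lceil m_0/u\rceil u\}$ and $I_u$ cover $m_0A+[0,m_0)$. Adjoining these two sets to $P_0$ gives a difference basis of $\Z_v$. It adds at most $2u+|A|=O((4/5)^{d/2}\sqrt v)$ elements.
\end{proof}

\section{Approximate difference families}

In this section we pass from cyclic groups to all the groups of Theorem \ref{thm:main}. The tool is an approximate form of the composition of difference families with difference matrices (cf.\ \cite{Ju}). Throughout the section, $N$ is an integer exceeding a suitable absolute constant.

A list on a finite set $Z$ is {\em $\varepsilon$-exact} if its multiplicities $m(z)$ satisfy $\sum_{z\in Z}|m(z)-1|\le\varepsilon|Z|$.

\begin{Definition}
An {\em $(N,\varepsilon)$-family} in $G$ is a family $\mathfrak F$ of lists of size $N$ on $G$ such that $\Delta\mathfrak F$ is $\varepsilon$-exact on $G$. An {\em $(N,t,\varepsilon)$-array} over a group $H$ is a list of columns $(s_i,h_i)_{i\in I_N}\in(I_t\times H)^N$ such that, for all $i\ne j$, the list of triples $(s_i,s_j,h_i-h_j)$ is $\varepsilon$-exact on $I_t^2\times H$.
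\end{Definition}

Thus a difference matrix is an $(N,1,0)$-array, and a TD$(N,t)$ is an $(N,t,0)$-array over the trivial group.

\begin{Lemma}\label{lem:compose}
Let $H$ be a subgroup of $G$ with an $(N,t,\varepsilon)$-array.
\begin{itemize}
\item[$1)$] If $G/H$ has an $(N,t',\varepsilon')$-array, then $G$ has an $(N,tt',\varepsilon+\varepsilon'+\varepsilon\varepsilon')$-array.
\item[$2)$] If $G/H$ has an $(M,\varepsilon')$-family with $M\ge tN^C$ and $\varepsilon'\le1$, then $G$ has an $(N,O(\varepsilon+\varepsilon'+1/N))$-family.
\end{itemize}
\end{Lemma}

\begin{proof}
1) Lift each column over $G/H$ to a column $(s'_i,g_i)$ over $G$. Combine it with each column $(s_i,h_i)$ over $H$ to form $((s_i,s'_i),g_i+h_i)$. Fix $i\ne j$. The columns arising from one lifted column cover the fibre over $(s'_i,s'_j,g_i-g_j+H)$ with error at most $\varepsilon t^2|H|$. There are at most $(1+\varepsilon')t'^2|G/H|$ lifted columns, and their fibres form an $\varepsilon'$-exact list. The claim follows.

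2) By 1) and Theorem \ref{thm:known}(1), $H$ has an $(N,u,\varepsilon)$-array with $u=t\lfloor M/(Nt)\rfloor$. From each member of the family take $Nu$ entries, lift them to $G$, and name them $g_{i,s}$ with $(i,s)\in I_N\times I_u$. For each column of the array, form the list $[g_{i,s_i}+h_i:i\in I_N]$.

For a fixed member and fixed $i\ne j$, the resulting differences give the union of the cosets $g_{i,s}-g_{j,s'}+H$, $s,s'\in I_u$, with error at most $\varepsilon u^2|H|$. These cosets account for all but a fraction $O(1/N)$ of the differences of the member. Summing the errors gives the claim.
\end{proof}

\begin{Lemma}\label{lem:arrays}
A group $H$ has
\begin{itemize}
\item[$1)$] an $(N,1,0)$-array, if it is elementary abelian and $|H|\ge N$;
\item[$2)$] an $(N,t,N^{-2})$-array with $t\le(N|H|)^C$, if it is cyclic;
\item[$3)$] an $(N,1,N^{-2})$-array, if it is cyclic and $|H|\ge N^{C\log N}$.
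\end{itemize}
\end{Lemma}

\begin{proof}
1) Take $N$ rows of the multiplication table of the field of order $|H|$.

2) By Theorem \ref{thm:known}(2), there is a prime $p\equiv1\pmod{2N^3|H|}$ with $p\le(N|H|)^C$. Regard $H$ as a subgroup of $\F_p^*$ of index $t$, and identify $\F_p^*$ with $I_t\times H$ by choosing coset representatives. The triples $(s,s',h-h')$ then correspond bijectively to the orbits of $H$ on $(\F_p^*)^2$ under scalar multiplication.

As columns, take one vector from each $H$-orbit of vectors $(a+ib)_{i\in I_N}$, $a,b\in\F_p$, with no zero entry. In any two rows, each orbit on $(\F_p^*)^2$ occurs at most once. The fraction of orbits missed is at most $Np/(p-1)^2\le N^{-2}$.

3) Take a difference basis $P$ of $H$ with $|P|^2\le(1+N^{-2})|H|$, by Theorem \ref{thm:basis}. Identify each part of a TD$(N,|P|)$ with $P$, and use the cliques as columns.
\end{proof}

\begin{Proposition}\label{prop:approx}
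A group $G$ of order $v$ has an $(N,O(1/N))$-family in each of the following cases:
\begin{itemize}
\item[{\rm(a)}] $G/H$ is cyclic, or elementary abelian of odd order, for a subgroup $H$ with $|H|\le N$, and $v\ge N^{C\log N}$;
\item[{\rm(b)}] $G$ is elementary abelian of odd non-prime order and $v\ge N^C$;
\item[{\rm(c)}] $\iota(G)\le N$ and $v\ge\exp(C\log^6N)$.
\end{itemize}
\end{Proposition}

\begin{proof}
(b) Let $v=p^a$. Put $q=p$ if $a=2$, and $q=p^{\lfloor a/3\rfloor}$ otherwise. Then $q\ge v^{1/5}$ and $G\cong\F_q^2\times H$, where $H$ is trivial or elementary abelian of order at least $q$. The parabola $\{(x,x^2):x\in\F_q\}$ is a $(q,1/q)$-family in $\F_q^2$. Apply Lemmas \ref{lem:arrays}(1) and \ref{lem:compose}(2).

Theorem \ref{thm:basis}, together with (b) applied to a larger block size, gives the following.
\begin{itemize}
\item[$(*)$] A group of order $u\ge N^{C\log N}$ that is cyclic, or elementary abelian of odd order, has an $(M,O(1/N))$-family with $M\ge u^c$.
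\end{itemize}

(a) A composition series of $H$ has at most $\log_2N$ factors. By Lemmas \ref{lem:arrays}(2) and \ref{lem:compose}(1), $H$ has an $(N,t,1/N)$-array with $t\le N^{O(\log N)}$. Apply $(*)$ to $G/H$, and then Lemma \ref{lem:compose}(2).

(c) We first show that every group $H$ has an $(N,t,1/N)$-array with $t\le\exp(O(\log^3N))$. If $H$ has rank at least $\log_2N$, it has an elementary abelian subgroup of order at least $N$. By Lemmas \ref{lem:arrays}(1) and \ref{lem:compose}(1), we may pass to the quotient without changing $t$ or the error. So we may assume that $H$ is a product of fewer than $\log_2N$ cyclic groups. Each of these has an $(N,t',N^{-2})$-array with $t'\le N^{O(\log N)}$, by part 2) or 3) of Lemma \ref{lem:arrays}. Composing them gives the required array.

Now let $L=C'\log^3N$ with $C'$ a large constant. If $v\ge e^{L^2}$, then $G$ has exponent at least $e^L$ or rank at least $L$. Hence some quotient $G/H$ of order at least $2^L$ is cyclic or elementary abelian. In the second case its order is odd, because $\iota(G)\le N$. Apply $(*)$ and Lemma \ref{lem:compose}(2).
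\end{proof}

\section{Transversal designs with a regular leave}

In this section we prove a decomposition theorem with polynomial bounds. Graphs are treated as integer vectors indexed by edges. A {\em sum of cliques} is a sum of $k$-cliques with nonnegative integer coefficients. From now on, $K=\binom k2$, and $r$ is the least power of $2$ with $r\ge k$.

\begin{Theorem}\label{thm:leave}
Let $k\ge3$ and $\mu\ge1$, and let $n\ge(k\mu)^C$ be a power of $r^2$. If a subgraph $F$ of $\Omega(k,n)$ is $\mu$-regular between every two parts, then $\Omega(k,n)-F$ decomposes into $k$-cliques.
\end{Theorem}

The following small trade is used here and again in Section 5.

\begin{Definition}\label{def:switch}
Given points $x,x',y,y'$, take a $(k-1)\times(k-1)$ grid. Its corner holds $y$ as a member of the first row and $y'$ as a member of the first column. Every other position holds a new point. Adjoining $x$ to each row and $x'$ to each column gives $2(k-1)$ blocks of size $k$. The {\em grid switch} interchanges $x$ and $x'$ in these blocks.
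\end{Definition}

Every new point is joined to both $x$ and $x'$, before and after the switch. So the switch replaces the pairs $xy,x'y'$ by $x'y,xy'$, and changes no other covered pair.

A {\em square} is a signed $4$-cycle $x'y+xy'-xy-x'y'$, with $x,x'$ in one part and $y,y'$ in another. The next lemma is an analogue of the improper Latin squares of Jacobson and Matthews \cite{JM}.

\begin{Lemma}\label{lem:square}
Let $Q$ be a square in $\Omega(k,r^2)$, and let $B,B'$ be vertex-disjoint $k$-cliques, one through each positive edge of $Q$. Then $\Omega(k,r^2)-B-B'+Q$ is a sum of cliques.
\end{Lemma}

\begin{proof}
All configurations $(Q,B,B')$ are isomorphic, so one example suffices. Number the parts $0,\dots,k-1$, and identify each with $\F_r^2$. Fix distinct $\alpha_1,\dots,\alpha_{k-1}\in\F_r$. For $\lambda,\lambda',a,b\in\F_r$, take the clique with vertex $(\lambda,\lambda')$ in part $0$ and vertex $(a+\lambda\alpha_i,b+\lambda'\alpha_i)$ in part $i\ge1$. These cliques form a TD$(k,r^2)$. Let $x=(0,1)$ and $x'=(1,0)$ in part $0$.

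Fix $a$, and consider the cliques with this $a$, with $\lambda=0$ and with $\lambda'\ne0$. They cover the edges from each $(0,\lambda')$, $\lambda'\ne0$, in part $0$ to all vertices $(a,b)$ of the other parts. They also cover the edges from $(a,b)$ to $(a,b')$, $b\ne b'$, between the other parts, and no further edges. This edge set is preserved when one permutation of $\F_r$ is applied to the second coordinates in parts $1,\dots,k-1$. So it has a decomposition containing any prescribed clique
$$\{x,(a,b_1),\dots,(a,b_{k-1})\}\qquad\mbox{with the $b_i$ distinct.}$$
Symmetrically, for each $b$ we may prescribe a clique $\{x',(a_1,b),\dots,(a_{k-1},b)\}$ with the $a_i$ distinct. These modifications affect disjoint sets of cliques, so they can be made together.

Take a Latin square $L$ on the symbols $I_{k-1}$, with rows and columns indexed by a $(k-1)$-subset $A$ of $\F_r$. In position $(a,b)$ of a grid, put the vertex $(a,b)$ of part $L(a,b)$. Let $y$ be the vertex in the corner $(a_0,b_0)$. Let $y'$ be the vertex $(a_*,b_0)$ of the same part, where $a_*\notin A$. By the previous paragraph, some TD$(k,r^2)$ contains all $2(k-1)$ blocks of Definition \ref{def:switch}.

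After the grid switch, the cliques sum to $\Omega(k,r^2)+Q$. Among them are the first row with $x'$ and the first column with $x$. These two are disjoint, and we take them as $B$ and $B'$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:leave}$]
Identify each part with $\F_n\supset\F_r$, and fix distinct $\alpha_1,\dots,\alpha_k\in\F_r$. The {\em line} $(a,b)\in\F_n^2$ is the clique with vertex $a+\alpha_ib$ in part $i$. Each edge lies on exactly one line. A {\em pencil} is a set of lines forming a coset of $\{(\lambda u,\lambda'u):u\in\F_n\}$, where $(\lambda,\lambda')\in\F_r^2$ is nonzero. The lines through a vertex form a pencil, and distinct pencils share at most one line.

We may also use the vertices of a line in two given parts as its coordinates. This change of coordinates lies in $GL_2(\F_r)$, so pencils have the same description in the new coordinates.

Fix $\theta\in\F_n\setminus\F_r$ and a $\mu$-subset $J$ of $\F_n$, and put
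$$\mathcal L_0=\{(a,\theta a+j):a\in\F_n,\ j\in J\}.$$
Every pencil contains exactly $\mu$ lines of $\mathcal L_0$. Hence the union $F_0$ of these lines is $\mu$-regular between every two parts. The other lines decompose $\Omega(k,n)-F_0$, and we shall use squares to replace $F_0$ by $F$.

\medskip\noindent{\em Step 1: relabelling $F$.}
Split $F$ into $K\mu\sqrt n$ matchings of size $\sqrt n$, each lying between two parts. Move $F$ by independent uniform permutations of the parts. An assignment of values to the ends of one or two edges is a bad event if it puts
\begin{itemize}
\item an edge on a line of $\mathcal L_0$, or
\item two edges on the same line, or
\item two edges of the same matching on lines of a common pencil.
\end{itemize}
For a given edge, the first outcome has probability $\mu/n$. The second has probability at most $1/n$ for adjacent edges and at most $1/n^2$ for disjoint edges. The third has probability $(r-1)/(n-1)$. So the bad events involving a given argument have total probability $O(k^3\mu^2/\sqrt n)$.

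For $a\in\F_n$, adding $(1+\alpha_i\theta)a$ in each part $i$ preserves the lines, the pencils and $\mathcal L_0$. These maps permute the bad events and are transitive on each part. Hence the total at a value equals the average total at the arguments of its part, and obeys the same bound.

By Theorem \ref{thm:LLL}(2), we may assume that no bad event occurs. The edges of $F$ then lie on distinct lines outside $\mathcal L_0$. Moreover, the lines of any pencil contain at most $\Lambda=2K\mu\sqrt n$ edges of $F\cup F_0$.

\medskip\noindent{\em Step 2: writing $F_0-F$ as a sum of squares.}
Between each two parts, split $F_0$ and $F$ into perfect matchings and pair them off. This writes $F_0-F$ as a sum of alternating cycles $\sum_{t=1}^{2s}(-1)^tp_tp_{t+1}$, where $s\ge2$ and indices are read modulo $2s$.

For each cycle introduce new variables $z_1,\dots,z_{2s}$, where $z_t$ ranges over the part containing $p_{t+1}$. Define the {\em outer squares}
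$$(-1)^t(p_tp_{t+1}-p_{t+1}z_{t+1}+z_{t+1}z_t-z_tp_t),\qquad1\le t\le2s,$$
and the {\em inner squares}
$$(-1)^{t+1}(z_tz_{t+1}-z_{t+1}z_{2s-t}+z_{2s-t}z_{2s+1-t}-z_{2s+1-t}z_t),\qquad1\le t\le s-1.$$
Each formal edge containing a variable occurs in exactly two squares, with opposite signs. So the squares sum to $F_0-F$. There are at most $3K\mu n$ of them. Each variable occurs in at most four squares, and two squares share at most one variable in each part.

Choose the variables independently and uniformly. Consider a square $Q$ with vertices $x,x'$ in one part and $y,y'$ in another. If $Q$ is outer, name them so that $xy$ is the edge $p_tp_{t+1}$. In the coordinates given by these two parts, let $W_Q$ consist of the $r^4$ lines
\begin{equation}\label{eq:cell}
(x,y)+(x'-x,\,y'-y)M,\qquad M\mbox{ a $2\times2$ matrix over }\F_r.
\end{equation}
These are distinct affine functions of the variables, and they include the lines of the four edges of $Q$.

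For an outer square, call the line with $M=0$ its {\em base line}. Call all other lines in \eqref{eq:cell}, for both kinds of square, {\em variable lines}. Each variable line is uniform either on all lines or on a pencil containing the base line of its square.

We claim that variable lines of two different squares are the same affine function only if both are the line of a common formal edge. Such squares must share a variable. Suppose first that one of them is inner, and name its vertices so that $x',y'$ do not occur in the other. A function \eqref{eq:cell} not involving $x',y'$ has $M=0$. It then involves both $x$ and $y$, so $xy$ is a common edge.

Otherwise the two squares are consecutive outer squares, with a common edge $p_tz_t$. Taking the part of $p_t$ as the first coordinate, the functions involving only $z_t$ are
$$\bigl(p_t+\lambda(z_t-p),\ p+\lambda'(z_t-p)\bigr),$$
where $p=p_{t-1}$ in one square and $p=p_{t+1}$ in the other. As $p_{t-1}\ne p_{t+1}$, equality forces $\lambda=0$ and $\lambda'=1$. This proves the claim.

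\medskip\noindent{\em Step 3: separating the squares.}
We exclude the following events.
\begin{itemize}
\item For some square, $x'-x$ and $y'-y$ are linearly dependent over $\F_r$. This has probability at most $(r+1)/n$.
\item A variable line contains an edge of $F\cup F_0$. This has probability at most $\Lambda/n$.
\item Variable lines of two different squares coincide, although they are different affine functions.
\end{itemize}
An event of the third kind has probability at most $1/n$. If the squares share no variable, its probability is at most $1/n^2$, unless both lines are uniform on the same pencil. For a given variable line, this exception arises from at most $\Lambda$ other squares.

Each event involves at most eight variables. The events involving a given variable have total probability
$$O\bigl(r^8(\Lambda+K\mu)/n\bigr)=O(k^{10}\mu/\sqrt n).$$
By Theorem \ref{thm:LLL}(1), we can choose the variables so that none of them occurs.

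Now the lines of $W_Q$ decompose a copy of $\Omega(k,r^2)$, whose parts are cosets of the $\F_r$-span of $x'-x$ and $y'-y$. The lines of the two positive edges of $Q$ are disjoint, since in each part their vertices differ by a nontrivial $\F_r$-combination of $x'-x$ and $y'-y$. Let $W_Q^*$ be $W_Q$ without these two lines. By Lemma \ref{lem:square}, $Q+\sum_{\ell\in W_Q^*}\ell$ is a sum of cliques.

The sets $W_Q^*$ are pairwise disjoint and avoid $\mathcal L_0$. Indeed, a base line in $\mathcal L_0$ belongs to a positive edge, and so it was removed. Any other base line lies in only one $W_Q$. A variable line is shared only by two squares with a common formal edge, and that edge is positive in one of them.

Let $\mathcal L_1$ be the set of lines lying neither in $\mathcal L_0$ nor in any $W_Q^*$. Then
$$\Omega(k,n)-F=\sum_{\ell\in\mathcal L_1}\ell+\sum_Q\Bigl(Q+\sum_{\ell\in W_Q^*}\ell\Bigr)$$
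is a sum of cliques. The left side is a simple graph, so this is a decomposition.
\end{proof}

\section{Exact difference families}

In this section we prove Theorem \ref{thm:main}. Let $|G|=v$ and $\iota=\iota(G)$. The {\em distance} of $g\in G$ is the set $\{g,-g\}$, and we also regard a list on $G$ as the list of its distances. A block of size $k$ determines $K$ distances, one for each pair of its entries. A list of distances is {\em decomposable} if it is a union of lists determined by blocks. Blocks may have repeated entries here, but this cannot happen when all distances are nonzero.

If $k$ is even, put $\Gamma=\Z_K$ and let $\gamma(T)=|T|\bmod K$ for a list $T$ of distances. If $k$ is odd, put $\Gamma=\Z_K\times G/2G$, and let $\gamma(T)$ also record the sum of $T$ modulo $2G$. The map $\gamma$ is additive, and by \eqref{eq:parity} it vanishes on decomposable lists. Let $D$ be the set of distances of $G\setminus X$. Admissibility says that $\gamma(D)=0$, and we must show that $D$ is decomposable.

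\subsection{Absorbers}

A random list $[a_1,\dots,a_l]$ on $G$ is {\em generic} if each $a_i$ is uniform on $G$ and $\Pr(a_i=\pm a_j)\le2\iota/v$ for $i\ne j$.

\begin{Lemma}\label{lem:absorber}
Let $T$ be a nonempty set of nonzero distances with $\gamma(T)=0$. There is a generic list $A_T$ such that $A_T$ and $A_T\cup T$ are always decomposable. Its length depends only on $k$ and $|T|$, and is $O(k^3|T|)$.
\end{Lemma}

\begin{proof}
Let $t_1,\dots,t_m$ represent $T$; here $K$ divides $m$, so $m\ge3$. Choose $m/K$ blocks with independent uniform entries. If $k$ is even, condition on the sum of all entries being congruent to $\sum t_i$ modulo $2G$. Let $T'=[t'_1,\dots,t'_m]$ consist of one difference for each pair of entries in a block. By \eqref{eq:parity}, we can choose $d$ with $\sum(t'_i-t_i)=2d$.

Choose $d_1,\dots,d_m$ uniformly subject to $\sum d_i=d$. Let $(a_1,c_1),\dots,(a_{2m},c_{2m})$ be the sequence
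$$(t_1,t'_1),\ (d_1,-d_1),\ (t_2,t'_2),\ (d_2,-d_2),\ \dots,\ (t_m,t'_m),\ (d_m,-d_m).$$
Choose $u_0$ uniformly and put $u_i=u_{i-1}+a_i-c_i$. Then $u_{2m}=u_0$.

For each $i$, take a grid switch with
$$x=0,\qquad y=a_i,\qquad y'=c_i,\qquad x'=a_i-u_i,$$
and with independent uniform new points. Let $Y_i$ contain one difference for each covered pair involving a new point, so $|Y_i|=O(k^3)$. The two states of the switch show that $Y_i\cup[a_i,u_{i-1}]$ and $Y_i\cup[c_i,u_i]$ are decomposable. Put
$$Y=Y_1\cup\dots\cup Y_{2m}\cup[u_1,\dots,u_{2m}]\cup[d_1,\dots,d_m].$$
Since $d_i$ and $-d_i$ have the same distance, both $Y\cup T$ and $Y\cup T'$ are decomposable. So is $T'$. Thus $A_T=Y\cup T'$ has the two required decompositions.

It remains to check that $A_T$ is generic. Every entry is uniform, and we consider pairs of entries in turn.
\begin{itemize}
\item Suppose that one entry lies in some $Y_i$. If a new point occurs in exactly one of the two entries, the bound is immediate. Otherwise the entries are $z-p$ and $z-p'$, up to sign, with $p,p'$ among $x,x',y,y'$. The pair $y,y'$ does not arise, so $p-p'$ is uniform or equals some $\pm t_j\ne0$. Hence $\Pr(p=p')\le1/v$, while $\Pr(2z=p+p')\le\iota/v$.
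\item Each $u_i$ is independent of all the $t'_j$ and $d_j$, and $\Pr(u_i=-u_j)\le\iota/v$. For $i\ne j$, the difference $u_i-u_j$ is either some $\pm(t_l-t'_l)$, or a function of $T'$ plus or minus twice a nonempty proper subsum of the $d_l$. Such a subsum is uniform given $T'$. So $\Pr(u_i=u_j)\le\iota/v$.
\item Given $T'$, any two of the $d_i$ are independent and uniform.
\item For $i\ne j$, some block entry occurs in exactly one of $t'_i$ and $t'_j$. Given the other block entries, it is uniform on $G$ or on a coset of $2G$. So each of the equations $t'_i=\pm t'_j$ has probability at most $\iota/v$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $w=k\iota\log v$ and $b=2\lceil w^{17}\rceil$. Let $n$ be the least power of $r^2$ with $n\ge w^{C_1}$. Here $C_1\ge60$ is a constant so large that Theorem \ref{thm:leave} applies for all $\mu\le w^{25}$. The constant $C$ of Theorem \ref{thm:main} is chosen last. We may therefore assume that $w$ is large and that $1\le|X|\le v/n^4$.

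\medskip\noindent{\em Step 1: panels.}
Let $k^j$ be the least power of $k$ with $k^j\ge n^4$. Let $m$ be the least integer that satisfies the bound in Theorem \ref{thm:known}(1) and is at least $h$, where we put $h=1$ in cases (b) and (c). Put $N=k^jnm$, so that
$$\log N=O\bigl(\log(k\iota h)+\log\log v\bigr).$$
We have $\iota\le2h$ in case (a) and $\iota=1$ in case (b). So for large $C$, the corresponding case of Proposition \ref{prop:approx} gives an $(N,O(n^{-4}))$-family in $G$.

Form the complete graph on the $N$ entries of each member, and label each edge by its distance. Divide the entries into $k$ equal parts, then divide each part in the same way, for $j$ rounds in all. This partitions all but a fraction $k^{-j}$ of the edges into graphs $\Omega(k,k^inm)$ with $0\le i<j$. A TD$(k,k^im)$ splits each such graph into copies of $\Omega(k,n)$.

Only $O(v/n^4)$ edges have a label that is repeated or lies outside $D$. Discard every copy containing such an edge, and call the remaining copies {\em panels}. We identify the edges of the panels with their labels. They form a set $E\subset D$ with
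$$0\le v-2|E|=O(k^2n^2\cdot v/n^4)\le v/n.$$

A {\em side} is the bipartite graph between two parts of a panel. A {\em star} is the set of $n$ edges of a side at one vertex. There are $2|E|/n\le v/n$ stars. By Theorem \ref{thm:leave}, $E\setminus F$ is decomposable whenever $F\subset E$ meets every star in the same number $\mu$ of edges, with $1\le\mu\le w^{25}$.

\medskip\noindent{\em Step 2: reserved edges.}
Put $d=\log_2(2n)$ and $\rho=bd/2$, so $\rho\le b\log v$. Identify the vertices of a side with $\F_2^d$, so that its parts are a hyperplane and the complement of that hyperplane. A proper subspace contains at most $n/2$ points of the complement, and $bd<n/2$. So we can greedily choose $b$ disjoint bases in the complement. Their Cayley graphs are $b$ edge-disjoint spanning $d$-cubes in the side. Let $R_0$ be the union of these cubes over all sides. It has the following property.
\begin{itemize}
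\item[(P1)] Let $f$ be an integer function on the stars with $|f-\rho|\le b/2$, whose sums over the two parts of each side are equal. Then some $T_0\subset R_0$ meets every star $\sigma$ in exactly $f(\sigma)$ edges.
\end{itemize}
To see this, fix a side. Put $\varphi=(f-\rho)/b$ on the first part and $\varphi=-(f-\rho)/b$ on the second. Then $\varphi$ has sum zero and $|\varphi|\le1/2$. Averaging $\varphi$ along the $d$ directions of a cube, one after another, reduces it to zero and moves at most $1/2$ along each edge. So each cube carries a flow with net outflow $\varphi$ and absolute value at most $1/2$ on every edge.

Give each edge the weight $1/2$ plus its flow from the first part to the second. These weights lie in $[0,1]$ and sum to $f(\sigma)$ on each star $\sigma$. The incidence matrix of a bipartite graph is totally unimodular, so there are also weights in $\{0,1\}$ with these sums. This proves (P1).

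\medskip\noindent{\em Step 3: an absorbing set.}
Let $R=R_0\cup(D\setminus E)=\{x_1,\dots,x_S\}$, with indices read modulo $S$. Then $S\le(\rho+1)v/n$.

For each $i$ and each $\beta\in\Gamma$, we draw lists $Z^+_{i,\beta}$ and $Z^-_{i,\beta}$ with $\gamma(Z^\pm_{i,\beta})=\pm\beta$. Each has the appropriate length between $3$ and $K+2$, and is uniform subject to its value of $\gamma$. Its entries are uniform and pairwise independent, so it is generic. We then draw an absorber, as in Lemma \ref{lem:absorber}, for each of the sets
\begin{equation}\label{eq:links}
Z^+_{i,\beta}\cup Z^-_{i,\beta},\qquad
Z^+_{i-1,\beta}\cup Z^-_{i,\beta},\qquad
Z^+_{i-1,\beta}\cup\{x_i\}\cup Z^-_{i,\beta+\gamma(\{x_i\})}.
\end{equation}
All these lists are drawn one at a time. Each is conditioned on being {\em valid}, which means that its distances are distinct, lie in $E\setminus R_0$, and have not been used before. We check below that this event has probability close to $1$. The union $A$ of all the lists has the following property.
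\begin{itemize}
\item[(P2)] $A\cup T$ is decomposable for every $T\subset R$ with $\gamma(T)=0$.
\end{itemize}
Indeed, put $\beta_i=\gamma(T\cap\{x_1,\dots,x_i\})$, so that $\beta_0=\beta_S=0$. The sets
$$Z^+_{i-1,\beta_{i-1}}\cup(T\cap\{x_i\})\cup Z^-_{i,\beta_i}
\qquad\mbox{and}\qquad
Z^+_{i,\beta}\cup Z^-_{i,\beta}\quad(\beta\ne\beta_i)$$
partition the union of $T$ and all the $Z^\pm_{i,\beta}$. Each appears in \eqref{eq:links}, so it is decomposable together with its absorber. The unused absorbers are decomposable by themselves.

The lengths of the lists are fixed in advance, and each is $O(k^5)$. Hence $|A|=O(k^7\iota S)$. The average number of edges of $A$ in a star is the fixed number
$$\mu_0=n|A|/|E|=O(k^7\iota\,b\log v)=O(w^{24}).$$
At any moment, $O(w^{24}v/n)$ elements of $G$ are unavailable. So a generic list of length $O(k^5)$ is invalid with probability
$$O(k^5w^{24}/n+k^{10}\iota/v)\le w^{-25}.$$

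A star corresponds to $2n$ elements of $G$. Given the past, a list of length $l$ therefore puts at most $2nl/(v(1-w^{-25}))$ edges in that star in expectation. As $2|E|\le v$, these bounds sum to at most $\mu_0/(1-w^{-25})\le\mu_0+1$.

Apply Theorem \ref{thm:Fr} with $s=O(k^5)$ and $\tau=C_2w^6\sqrt b$, where $C_2$ is a large constant. Since $s(\mu_0+1)\log v=O(w^{12}b)$, the failure probability for each star is less than $1/v$. So we can fix $A$ such that every star contains at most
$$\mu_1=\lceil\mu_0+1+\tau\rceil$$
of its edges.

\medskip\noindent{\em Step 4: filling the deficient stars.}
Call a star, or its centre within the side, {\em deficient} if it currently holds fewer than $\mu_1$ chosen edges, starting from $A$. The total deficiency is at most $(\tau+2)v/n$.

In each side, keep choosing unused edges outside $R_0$ that join two deficient vertices, for as long as possible. The two parts always have equal total deficiency. When the process stops, any two deficient vertices in opposite parts are joined by a chosen or reserved edge. So each part has at most $\mu_1+2\rho$ deficient vertices, and its remaining deficiency is $O(w^{48})$. Since $n\ge w^{60}$, we can remove this deficiency by choosing unused edges outside $R_0$ that lead to distinct non-deficient vertices.

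Let $A_1$ be the set of all edges added in this step. Then $|A_1|=O(\tau v/n)$, and every star contains $\mu_1$ or $\mu_1+1$ edges of $A\cup A_1$.

For each distance $\{g,-g\}$ in $A_1$, draw a block $[0,g,z_3,\dots,z_k]$ with independent uniform $z_i$. Its other $K-1$ distances form a generic list. Condition on this list being valid, where all of $A\cup A_1$ now counts as used. The bound on unavailable elements from Step 3 still holds. Let $A_2$ be the union of these lists, so that $A_1\cup A_2$ is decomposable.

For each star, the conditional expectations now sum to $O(k^2\tau)$, and each list contributes at most $k^2$. Since $\tau\ge\log v$, Theorem \ref{thm:Fr} lets us choose $A_2$ with $O(k^2\tau)$ edges in every star. We have $k^2\tau=O(w^8\sqrt b)=O(b/\sqrt w)$. So $F_1=A\cup A_1\cup A_2$ satisfies
$$\mu_1\le|F_1\cap\sigma|\le\mu_1+b/2\qquad\mbox{for every star }\sigma.$$

\medskip\noindent{\em Step 5: completion.}
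Put $\mu=\mu_1+\rho\le w^{25}$, and apply (P1) to $f(\sigma)=\mu-|F_1\cap\sigma|$. We obtain $T_0\subset R_0$ such that $F=F_1\cup T_0$ meets every star in exactly $\mu$ edges. Put $T=T_0\cup(D\setminus E)\subset R$. Then $D$ is the disjoint union
$$D=(E\setminus F)\cup(A_1\cup A_2)\cup A\cup T.$$
The first three sets are decomposable, by Theorem \ref{thm:leave}, Step 4 and (P2) respectively. Hence $\gamma(T)=\gamma(D)=0$. By (P2), $A\cup T$ is decomposable, and therefore so is $D$.\qed

\section{Applications}

In each application we use Theorem \ref{thm:main}(a). Its condition on $|X|$ follows from the stated bounds after enlarging $C$, so only admissibility has to be examined.

\subsection{Relative difference families and group divisible designs}

The translates of the blocks of a relative $(hq,h,k,1)$-DF form a group divisible design with block size $k$ and type $h^q$. For the groups studied in \cite{CCFW} we obtain the following.

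\begin{Theorem}\label{thm:HF}
Let $k\ge3$, let $H$ be a group of order $h$, and let $q\ge(kh)^{C\log(kh)}$ be an odd prime power. An $(H\times\F_q,H\times\{0\},k,1)$-DF exists if and only if $k(k-1)$ divides $h(q-1)$, except that none exists when $k$ is odd, $h\equiv2\pmod4$ and $q\equiv3\pmod4$.
\end{Theorem}

\begin{proof}
As representatives in condition 2), take $H\times Y$, where $Y$ contains one element of each pair $\{y,-y\}$ in $\F_q^*$. The condition becomes $\frac{q-1}2\sum_{x\in H}x\in2H$. The sum of the elements of $H$ is zero unless $H$ has exactly one involution, in which case it is that involution. A unique involution lies outside $2H$ exactly when $h\equiv2\pmod4$.
\end{proof}

For $h=k$, the bound $k^{(2+o(1))k}$ obtained from Paley strong difference families is thus replaced by $k^{O(\log k)}$, and $k$ need not be a prime power.

\subsection{Cyclic and rotational balanced incomplete block designs}

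\begin{Theorem}\label{thm:cyclic}
Let $k\ge3$, $v=gu\ge k^{C\log k}$ and $u\ge(k\log v)^C$. A cyclic $(v,g,k,1)$-DF exists if and only if $k(k-1)$ divides $g(u-1)$, except that none exists when $k$ is odd, $g\equiv2\pmod4$ and $u\equiv2,3\pmod4$.
\end{Theorem}

\begin{proof}
Assume the divisibility condition. If $v$ is odd, there is nothing more to check. If $v$ is even, then $g$ is even because $g(u-1)$ is, and so the subgroup of order $g$ contains the involution. Condition 2) then asks for an even number of odd distances outside this subgroup. That number is $gu/4$ for even $u$, and $g(u-1)/4$ for odd $u$.
\end{proof}

A $(v,k,1)$ balanced incomplete block design (BIBD), or Steiner $2$-design, is {\em cyclic} if it has an automorphism that is a single $v$-cycle. It is {\em $1$-rotational} if it has an automorphism with one fixed point and one cycle of length $v-1$.

\begin{Theorem}
Let $k\ge3$ and $v\ge k^{C\log k}$.
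\begin{itemize}
\item[$1)$] A cyclic $(v,k,1)$-BIBD exists if and only if $v\equiv1$ or $k\pmod{k(k-1)}$.
\item[$2)$] A $1$-rotational $(v,k,1)$-BIBD exists if $v\equiv k\pmod{k(k-1)}$, provided that $(v-1)/(k-1)\equiv0,1\pmod4$ when $k\equiv3\pmod4$.
\end{itemize}
\end{Theorem}

\begin{proof}
1) Suppose that a block of a cyclic design has a nontrivial stabilizer $U$. A translation between two cosets of $U$ in the block must fix the block, so the block is a single coset of $U$. Thus the design comes from a cyclic $(v,g,k,1)$-DF with $g\in\{1,k\}$. Conversely, such a DF gives a cyclic design, with the cosets of the subgroup added when $g=k$. Apply Theorem \ref{thm:cyclic}.

2) Develop a cyclic $(v-1,k-1,k,1)$-DF from Theorem \ref{thm:cyclic}. Add as blocks the cosets of the subgroup of order $k-1$, each extended by one common new point.
\end{proof}

\subsection{Optical orthogonal codes}

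A $(v,k,1)$ {\em optical orthogonal code} is a family of $k$-subsets of $\Z_v$ with no repeated difference. Its size is at most the Johnson bound $J=\lfloor(v-1)/(k(k-1))\rfloor$. The maximum size is known for $k=3$ (see \cite{CSW}) and $k=4$ \cite{ZCF}, and it is $(1-o(1))J$ for fixed $k$ \cite{Ch}.

\begin{Theorem}
Let $k\ge3$ and $v\ge k^{C\log k}$. A largest $(v,k,1)$ optical orthogonal code has $J-1$ codewords if $k$ is odd, $v\equiv2\pmod{k(k-1)}$ and $v\equiv4,6\pmod8$. In all other cases it has $J$ codewords.
\end{Theorem}

\begin{proof}
The available distances are represented by $1,\dots,\lfloor(v-1)/2\rfloor$. Their number is $JK+s$ with $0\le s<K$. Let $X$ consist of the solutions of $2g=0$ and the elements of $s$ omitted distances. If $v$ is odd or $k$ is even, then $(\Z_v,X,k)$ is admissible.

Let $v$ be even and $k$ odd. We need the retained distances to have an even sum, which can be arranged if $s\ge1$. If $s=0$, then $v\equiv2\pmod{k(k-1)}$ and the sum is $\binom{v/2}2$. This is odd exactly when $v\equiv4,6\pmod8$. In that case no code has $J$ codewords, and omitting $K$ distances with odd sum gives a code with $J-1$ codewords.
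\end{proof}

\section{Concluding remarks}

The following heuristic indicates why an algebraic starting point matters. A cyclic $(v,k,1)$-DF has $t=(v-1)/(k(k-1))$ blocks, and up to translation there are at most $v^{(k-1)t}$ ways to choose them. If their $Kt$ distances were independent and uniform, they would be distinct with probability about $e^{-Kt}$. This model predicts no difference family once $k$ exceeds roughly $2\log v$. Theorem \ref{thm:main} gives difference families far beyond that point, even when $v$ is prime.

We have not proved a polynomial bound for cyclic groups. The arguments of Sections 4 and 5 lose only powers of $k\log v$, and the extra factor $\log k$ in the exponent comes entirely from the error term in Theorem \ref{thm:basis}. If every $\Z_v$ had a difference basis of size $\sqrt v+O(v^{1/2-c})$, the same proof would give cyclic difference families for all admissible $v\ge k^C$.

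The constants have not been optimized, and the method says nothing about small cases such as those left open in \cite{CCFW}. It would also be interesting to obtain comparable bounds for non-abelian groups, to which the proof of Lemma \ref{lem:absorber} does not apply.

\begin{thebibliography}{99}\small

\bibitem{BG} T. Banakh and V. Gavrylkiv, Difference bases in cyclic groups, arXiv:1702.02631.

\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo and D. Osthus, Edge-decompositions of graphs with high minimum degree, Adv. Math. 288 (2016), 337--385.

\bibitem{B99} M. Buratti, Old and new designs via difference multisets and strong difference families, J. Combin. Des. 7 (1999), 406--425.

\bibitem{BP} M. Buratti and A. Pasotti, Combinatorial designs and the theorem of Weil on multiplicative character sums, Finite Fields Appl. 15 (2009), 332--344.

\bibitem{CCFW} Y. Chang, S. Costa, T. Feng and X. Wang, Strong difference families of special types, Discrete Math. 343 (2020), 111776.

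\bibitem{Ch} Y. M. Chee, A $G$-invariant Erd\H{o}s--Hanani theorem with applications to optical orthogonal and constant-weight codes, arXiv:2610.10973.

\bibitem{CES} S. Chowla, P. Erd\H{o}s and E. G. Straus, On the maximal number of pairwise orthogonal Latin squares of a given order, Canad. J. Math. 12 (1960), 204--208.

\bibitem{CSW} F. R. K. Chung, J. A. Salehi and V. K. Wei, Optical orthogonal codes: design, analysis and applications, IEEE Trans. Inform. Theory 35 (1989), 595--604.

\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.

\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, Problems and results on $3$-chromatic hypergraphs and some related questions, in: Infinite and Finite Sets, North-Holland, 1975, 609--627.

\bibitem{FR} A. D. Forbes and C. G. Rutherford, Steiner systems with large block size, arXiv:2611.38904.

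\bibitem{Fr} D. A. Freedman, On tail probabilities for martingales, Ann. Probab. 3 (1975), 100--118.

\bibitem{HS} D. G. Harris and A. Srinivasan, A constructive Lov\'asz local lemma for permutations, Theory Comput. 13 (2017), Article 17.

\bibitem{In} A. E. Ingham, On the difference between consecutive primes, Quart. J. Math. 8 (1937), 255--266.

\bibitem{JM} M. T. Jacobson and P. Matthews, Generating uniformly distributed random Latin squares, J. Combin. Des. 4 (1996), 405--437.

\bibitem{Ju} D. Jungnickel, Composition theorems for difference families and regular planes, Discrete Math. 23 (1978), 151--158.

\bibitem{Ke} P. Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{LL} H. Lin and S. Li, Settling the optimal exponent relating sumsets and difference sets, arXiv:2607.27199.

\bibitem{Li} Yu. V. Linnik, On the least prime in an arithmetic progression I, II, Mat. Sbornik 15 (1944), 139--178 and 347--368.

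\bibitem{LS} L. Lu and L. Sz\'ekely, Using Lov\'asz local lemma in the space of random injections, Electron. J. Combin. 14 (2007), R63.

\bibitem{MP} A. M\"uyesser and A. Pokrovskiy, A random Hall--Paige conjecture, Invent. Math. 240 (2025).

\bibitem{Pe} R. Peltesohn, Eine L\"osung der beiden Heffterschen Differenzenprobleme, Compositio Math. 6 (1939), 251--257.

\bibitem{RR} L. R\'edei and A. R\'enyi, On the representation of the numbers $1,2,\dots,N$ by means of differences, Mat. Sbornik 24 (1949), 385--389.

\bibitem{Si} J. Singer, A theorem in finite projective geometry and some applications to number theory, Trans. Amer. Math. Soc. 43 (1938), 377--385.

\bibitem{Wi} R. M. Wilson, Cyclotomy and difference families in elementary abelian groups, J. Number Theory 4 (1972), 17--47.

\bibitem{ZFW} M. Zhang, T. Feng and X. Wang, The existence of cyclic $(v,4,1)$-designs, Des. Codes Cryptogr. 90 (2022), 1611--1628.

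\bibitem{ZCF} C. Zhao, Y. Chang and T. Feng, The existence of optimal $(v,4,1)$ optical orthogonal codes achieving the Johnson bound, IEEE Trans. Inform. Theory 70 (2024).

\end{thebibliography}

\end{document}
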